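\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\begin{document}
\title[Oka manifolds with measure hyperbolic conjugates]{Projective
varieties which are Oka for one complex embedding and measure
hyperbolic for another}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct smooth projective varieties over number fields which are
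Oka manifolds at prescribed archimedean places and measure hyperbolic
at all the others. Over $\C$, conjugate pairs of this kind exist in
every dimension $n\ge4$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected complex manifold of dimension $n$. It is
\emph{Oka} if holomorphic maps to $X$ defined near compact convex
subsets of any $\C^m$ can be approximated by entire maps (\cite{F}).
Oka manifolds are \emph{dominable}: some holomorphic map $\C^n\to X$ has
rank $n$ somewhere. The Kobayashi--Eisenman pseudovolume of
$\zeta\in\bigwedge^nT_xX$ is
\[
\Psi_X(\zeta)=\inf\{|\lambda| : f:\B^n\to X \text{ holomorphic},\
f_*(\lambda\,\partial_1\wedge\dots\wedge\partial_n|_0)=\zeta\}.
\]
One calls $X$ \emph{measure hyperbolic} if the measure given by
$\Psi_X^2$ is positive on all non-empty open sets. Such a manifold is
not dominable.

For projective manifolds these properties were long expected to be
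algebraic. Kobayashi's conjecture, taken up by Lang, equates measure
hyperbolicity with being of general type, and it holds for surfaces
(see \cite{L}, \cite{V}). Dominability has been related to the
classification of surfaces (\cite{BL}) and to Campana's special
varieties (\cite{C}). Any characterization in algebraic terms would give
a positive answer to the following question:
\emph{Let $X$ be a smooth projective variety over a number field $k$.
Are the Oka property, dominability and measure hyperbolicity of $X(\C)$
independent of the embedding $k\to\C$?}

Wu and Zhou (\cite{WZ}) recently disproved Kobayashi's conjecture by
blowing up abelian varieties of dimension $n\ge1000$. In these dimensions
they found families whose Oka locus is dense and of measure zero. They
also found dominable varieties $X$ with a non-dominable conjugate
$X^\sigma$, $\sigma\in\Aut(\C)$.

Their construction uses periods and translation vectors chosen outside
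sets of measure zero, so it does not produce varieties over number
fields. It also leaves room for an algebraic characterization in
dimensions below $1000$. We answer the question negatively for all three
properties, and over $\C$ we lower the dimension to four.

\begin{maintheorem}\
\begin{enumerate}
\item Let $k$ be a number field and $S$ any set of archimedean places of
$k$. There is a smooth projective variety of dimension $27$ over $k$
which is Oka at the places in $S$ and measure hyperbolic at all other
archimedean places.
\item For every $n\ge4$ there are a smooth complex projective $n$-fold
$X$ and $\sigma\in\Aut(\C)$ such that $X$ is measure hyperbolic and
$X^\sigma$ is Oka.
\end{enumerate}
\end{maintheorem}

Statement (2) is false for $n\le2$. We do not decide the case $n=3$.

\section{Proof of the Main theorem}
A \emph{modification} of an abelian variety $A$ is a birational morphism
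$X\to A$ with $X$ smooth and projective. Let $K\subset\C$ be an imaginary
cyclic extension of $\Q$ of degree $2n$, let $g$ generate its Galois
group, and put $\Phi(x)=(x,gx,\dots,g^{n-1}x)$. If $\Lambda$ is a lattice
in $\Phi(K)$, we call the abelian variety $\C^n/\Lambda$ \emph{of cyclic
type}.

Such fields exist for all $n$: take the subfield of degree $2n$ of
$\Q(\zeta_p)$, where $p\equiv 2n+1 \bmod 4n$ is prime. After an isogeny
the abelian variety is principally polarized. The Jacobian $B$ of
$y^2=x^7+1$ is of cyclic type, because $\zeta_7$ acts on the holomorphic
forms with the exponents $1,3,3^2$ modulo $7$.

It therefore suffices to prove the following.

\begin{theorem}\label{thm}
In part $(1)$ of the Main theorem one can take a modification of
$B^9_k$. In part $(2)$ one can take for $X$ and $X^\sigma$ modifications
of any given principally polarized abelian $n$-fold of cyclic type.
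\end{theorem}

A surface which meets the centre of a blow-up in an isolated point does
not lift. If every long disc in $A$ passes very close to a centre of
codimension two, then the image of a ball which does lift can be long in
one direction only by being thin in the others. This bounds its Jacobian.
If instead the centre stays away from $n$ independent lines, the blow-up
is Oka. We choose a centre which is in the first position for one
embedding and in the second for another.

Centres transverse to all real four-dimensional subtori were introduced by
Winkelmann (\cite{W}). The lifting obstruction for balls and the use of
two positions of the centre appear in \cite{WZ}. We add Diophantine
estimates for the cyclic type, an open condition on the centre which
requires no random choice, an equidistribution estimate for curved discs,
an averaging argument for the Jacobian, and a criterion for the Oka
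property.

We fix some terminology. Write $A=\C^n/\Lambda$, let $\langle\ ,\ \rangle$
be the hermitian product, and let $D_L=\{u\in\C:|u|<L\}$. Constants
implied by $\lesssim$ and $O(\cdot)$ depend only on the fixed geometric
data. A non-zero pair $s$ of sections of a line bundle on $A$ defines an
ideal sheaf $I_s$ with zero set $Z_s$. Let $Z_s^\circ\subset Z_s$ be the
set where $ds$ has rank two. We call $Z_s$ \emph{$\alpha$-transverse} to a
complex plane $\Pi$ at $z\in Z^\circ_s$ if every unit vector of $\Pi$ has
distance at least $\alpha$ from $T_zZ_s$. An \emph{$(L,\alpha)$-disc} with
direction $v$, $|v|=1$, is a holomorphic map $\gamma:D_L\to\C^n$ with
\[
\langle\gamma',v\rangle=1,\qquad |\gamma'-v|\le\alpha .
\]

\begin{definition}
A \emph{system} is a finite family $\cS$ of pairs $s$ as above.
\begin{enumerate}
\item A surjective morphism $X\to A$ \emph{resolves} $\cS$ if all ideals
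$I_s\mathcal O_X$, $s\in\cS$, are invertible.
\item $\cS$ is \emph{transversal} if for every $x\in\C^n$, every real
four-dimensional subspace $U$ and every complex plane $\Pi$ there are
$s\in\cS$ and $z\in x+U$ such that $s(z)=0$ and $ds_z$ is injective on
$U$ and on $\Pi$.
\item $\cS$ is a \emph{$c$-obstacle} if there are $\alpha>0$ and compact
sets $W_s\subset Z_s^\circ$ with the following property. For all large
$L$, all orthonormal pairs $(v,w)$ and all $(L,\alpha)$-discs $\gamma$
with direction $v$, there are $s\in\cS$, $z\in W_s$ and $u\in D_{L/2}$
such that $\dist_A(\gamma(u),z)\lesssim L^{-c}$ and $Z_s$ is
$\alpha$-transverse to $\C v+\C w$ at $z$.
\end{enumerate}
\end{definition}

Hironaka's principalization of $\prod_sI_s$ is a modification which
resolves $\cS$. It is an isomorphism outside $\bigcup Z_s$, and it exists
over any field of definition of $A$ and the product ideal.

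\begin{proof}[Proof of Theorem~\ref{thm}]
$(1)$. Let $A=B^9$ and let $\mathcal P$ be the set of homomorphisms
$\mathrm{pr}_i$ and $\mathrm{pr}_i\pm\mathrm{pr}_j$ ($i\ne j$) from $A$ to
$B$. The periods of $B$ fixed by complex conjugation form a primitive
Lagrangian sublattice. We may thus write
$B=\C^3/(\Z^3+\tau\Z^3)$, with $\tau$ in Siegel space, in such a way that
conjugation is $z\mapsto\bar z$. We use the product coordinates on $A$.
The compact sets $\cT_B\subset B$ and $\cT_A\subset A$ defined in
\eqref{defT} below are then invariant under conjugation, and
$p(\cT_A)\subset\cT_B$ for $p\in\mathcal P$.

Both $B$ and $A$ have symmetric theta divisors $\Theta$ defined over
$\Q$. Fix a large $m$. Let $M$ be the $\Q$-vector space of tuples
consisting of a fixed large number of pairs of sections of
$\mathcal O(2m\Theta)$ on $B$, and as many on $A$. Among the
$(a,b)\in M_\C^2$ for which no pair in $a\pm ib$ is zero, consider the
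subsets given by the following conditions.
\begin{itemize}
\item[$\Omega_+$:] The zero sets of all pairs in $a\pm ib$ miss $\cT_B$,
respectively $\cT_A$.
\item[$\Omega_-$:] The tuple $a+ib$ consists of a transversal system on
$B$ and a transversal system on $A$.
\end{itemize}
Both sets are open and meet $M_\R^2$, by Proposition~\ref{theta} and
Lemma~\ref{open}. Choose an embedding $k\to\C$ for each archimedean place.
The choice is immaterial, since our properties are preserved by complex
conjugation. Weak approximation gives $(a,b)\in M_k^2$ which lies in
$\Omega_+$ at the places of $S$ and in $\Omega_-$ at the others.

Take the product of the ideals of the pairs in $a\pm ib$ on $A$ and of the
pull-backs, under all $p\in\mathcal P$, of those on $B$. It is symmetric
in $\pm i$, hence defined over $k$. Let $X\to A_k$ be its
principalization. At a place of $S$ this is an isomorphism near $\cT_A$,
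so $X$ is Oka by Proposition~\ref{oka}. At the other places $X$ is measure
hyperbolic by Proposition~\ref{jac}(2).

$(2)$. Take the pair $(s_1,s_2)$ of Proposition~\ref{theta}, with
$\cL=\mathcal O(2m\Theta)$ very ample. Let $\Omega$ be the open set of
pairs of sections of $\cL^3$ without common zero on $\cT_A$. It contains
$(s_1^3,s_2^3)$, and $s_1,s_2$ have a common zero in $A$ by ampleness.
Thus Proposition~\ref{random} applies. It gives $s^1,\dots,s^J\in\Omega$
and an open set $O\subset A^q$.

Let $k_0$ be a countable algebraically closed field of definition of $A$
and the $s^j$. Call a point generic if it lies in no proper subvariety
defined over $k_0$. If $b\in O$ is generic, then $(a,b)\in A^{N+q}$ is
generic for almost all $a$. Hence there is a generic $(a,b)$ such that the
translates of the $s^j$ by the $a_i+b_l$ form a $\frac25$-obstacle. Its
principalization $X$ is measure hyperbolic by Proposition~\ref{jac}(1).

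The generic points are dense and form a single orbit of $\Aut(\C/k_0)$.
Choose $\sigma$ in this group which moves $(a,b)$ so close to the origin
that all the sets $Z_{s^j}+\sigma(a_i+b_l)$ miss $\cT_A$. Then
$X^\sigma\to A$ is an isomorphism near $\cT_A$, and $X^\sigma$ is Oka by
Proposition~\ref{oka}.
\end{proof}

\section{Centres which avoid $n$ lines}
We use the following theorem of An, Du, Guo, Wang and Xie
(\cite[Theorem~1.9 and Lemma~2.1]{A}).

\emph{Let $X$ be a connected complex $n$-fold. Suppose that every point
$x$ outside a proper closed analytic subset has a neighbourhood $V$ and
holomorphic maps $h_1,\dots,h_n:V\times\C\to X$ such that $h_j(y,0)=y$ and
the vectors $\partial_th_j(x,0)$ span $T_xX$. Then $X$ is Oka.}

\begin{proposition}\label{oka}
Let $n\ge2$, let $v_1,\dots,v_n$ be a basis of $\C^n$, and let $X\to A$ be
a modification which is an isomorphism near the closures of the images of
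the lines $\C v_j$. Then $X$ is Oka.
\end{proposition}
\begin{proof}
Let $Z\subset\C^n$ be the preimage of the set over which $X\to A$ is not
an isomorphism. It has codimension at least two and positive distance from
the lines $\C v_j$.

Put $\Sigma=\{t\neq1:|\arg(t-1)|<\pi/2n\}$. By Arakelian's approximation
theorem there is an entire function $h$ with $|h(t)+2\log(2-t)|\le1$ on
$\C\setminus\Sigma$. The function $e=\exp(h-h(0))$ has no zeros, $e(0)=1$,
and $e(t)=O(|t|^{-2})$ outside $\Sigma$. Let $\zeta=\exp(2\pi i/n)$. For
$x=\sum x_jv_j\notin Z$ and $w\in\C^n$ set
\[
\gamma_w(t)=\sum_{j=1}^n(x_j+w_jt)\,e(\zeta^{-j}t)\,v_j .
\]
The sectors $\zeta^j\Sigma$ are disjoint. Hence the distance from
$\gamma_w(t)$ to $\bigcup\C v_j$ tends to zero as $t\to\infty$.

We have $\gamma_w(0)=x$, and for $t\ne0$ the map $w\mapsto\gamma_w(t)$ is
an affine isomorphism. So $\{(t,w):\gamma_w(t)\in Z\}$ has dimension at
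most $n-1$. For almost all $w$ the curve $\gamma_w$ therefore misses $Z$,
and then it has positive distance from $Z$. Since
$w\mapsto\gamma_w'(0)$ is also an affine isomorphism, we can choose $n$
such curves with independent derivatives at $0$. For $y$ near $x$ the maps
$(y,t)\mapsto y-x+\gamma_w(t)$ avoid $Z$. They lift to $X$, and the quoted
theorem applies.
\end{proof}

\begin{remark}
The maps just constructed show directly, without \cite{A}, that $\Psi_X$
vanishes outside the exceptional locus.
\end{remark}

Let $A=\C^n/(\Z^n+\tau\Z^n)$ be principally polarized, with
$Y=\operatorname{Im}\tau$ and symmetric theta divisor $\Theta$. Let
$\Gamma\subset\R^n/\Z^n$ be the union of the $n$ coordinate circles, and
put
\begin{equation}\label{defT}
\cT_A=\{x+\tau y : x\in\R^n/\Z^n,\ y\in\Gamma\}.
\end{equation}
This compact set contains the images of the $n$ independent lines
$\C Ye_j$. It is used in \cite{WZ} for $\tau$ close to $iI$. We need
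arbitrary $\tau$.

\begin{proposition}\label{theta}
For all large $m$ there are two sections of $\mathcal O(2m\Theta)$ without
common zero on $\cT_A$.
\end{proposition}
\begin{proof}
The bundle does not depend on the choice of the symmetric divisor
$\Theta$. Consider the theta function of level $m$
\[
\vartheta_m(z)=\sum_{p\in\Z^n}\exp(\pi i m\,p^t\tau p+2\pi i m\,p^tz).
\]
At $z=x+\tau y$ the moduli of its terms are, up to a common factor,
$\exp(-\pi m(p+y)^tY(p+y))$. Let $W\subset\R^n/\Z^n$ be the set of $y$ for
which the minimum of $(p+y)^tY(p+y)$ is attained by more than one $p$.
Over a compact set disjoint from $W$ one term dominates the sum of all
others when $m$ is large, so $\vartheta_m\ne0$ there.

The preimage of $W$ in $\R^n$ is a locally finite union of compact pieces
of hyperplanes. Each coordinate axis crosses it in a discrete set or runs
along it for some intervals. In either case $\Gamma\cap W$ is a finite
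union of points and arcs. To dispose of arcs, first replace $W$ by $W-a_0$
for a general $a_0$, which amounts to translating $\vartheta_m$ by
$\tau a_0$. For general $a_0$ the set
\[
F=\Gamma\cap\big((W-a_0)\cup(W+a_0)\big)
\]
is finite. For general $a_1$ it is disjoint from $(W-a_1)\cup(W+a_1)$.
Thus $\Gamma$ is a union of compact sets $\Gamma_0,\Gamma_1$ with
$\Gamma_j\cap(W\pm a_j)=\emptyset$. The functions
\[
\vartheta_m(z+\tau a_j)\,\vartheta_m(z-\tau a_j),\qquad j=0,1,
\]
are sections of $\mathcal O(2m\Theta)$, and for large $m$ the $j$-th one
has no zero with $y\in\Gamma_j$.
\end{proof}

\section{Lattices of cyclic type}
In this section $A=\C^n/\Lambda$ is of cyclic type. We have
$2\operatorname{Re}\langle\Phi(x),\Phi(y)\rangle=
\operatorname{Tr}(x\bar y)$, so the dual lattice $\Lambda^*$ with respect
to $\operatorname{Re}\langle\ ,\ \rangle$ also lies in $\Phi(K)$. The
symbol $\perp$ refers to this real scalar product.

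\begin{lemma}\label{liouville}
Let $r\le n$ and let $\lambda_1,\dots,\lambda_r$ be $\R$-independent
elements of $\Lambda$, or of $\Lambda^*$. Let $V$ and $\psi$ be the norms
of their exterior products over $\R$ and over $\C$ respectively. Then
\[
\psi\gtrsim V^{-(r-1)/(n-r+1)}.
\]
\end{lemma}
\begin{proof}
Write $\lambda_j=\Phi(x_j)$ and $d=\det(g^{i-1}x_j)_{1\le i,j\le r}$. Then
$d\ne0$ by Casorati's criterion. Indeed, after scaling the rows we may
assume $x_1=1$. Subtracting consecutive rows leaves the analogous
determinant for the $r-1$ elements $gx_j-x_j$. These are independent
because $\ker(g-1)=\Q$, and induction applies.

The denominator of $d$ is bounded, so $\prod_{k=0}^{2n-1}|g^kd|\gtrsim1$.
Each $g^kd$ is a minor of the $2n\times r$ matrix $(g^ix_j)$, hence is
$O(V)$. For $2(n-r+1)$ values of $k$ its rows all belong to $\Phi$ or all
belong to $\bar\Phi=g^n\Phi$, and then $|g^kd|\le\psi$. Thus
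$\psi^{2(n-r+1)}V^{2(r-1)}\gtrsim1$.
\end{proof}

\begin{lemma}\label{resonant}
Let $n\ge3$ and $|v|\ge1$. If $\epsilon P^{n^2-1}$ is sufficiently small,
then
\[
R(v,P,\epsilon)=\{\xi\in\Lambda^*:|\xi|\le P,\
|\langle v,\xi\rangle|\le\epsilon\}
\]
is contained in $U^\perp$ for some real four-dimensional subspace $U$.
\end{lemma}
\begin{proof}
For $n$ elements of this set which are independent over $\R$ we would have
$V\le P^n$ and $\psi\lesssim\epsilon P^{n-1}$, contradicting
Lemma~\ref{liouville}. So its real span has dimension at most
$n-1\le2n-4$.
\end{proof}

\begin{lemma}\label{count}
Let $n\ge4$, $v\ne0$ and $0<t\lesssim1\lesssim H$. The set
$\{x:|x|\le H,\ \dist(x,\C v)\le t\}$ contains $O(H+H^2t^3)$ points of
$\Lambda$.
\end{lemma}
\begin{proof}
The set lies in a centred ellipsoid with semi-axes $2H$ along $\C v$ and
$2t$ in the orthogonal directions. Let $U$ be the real span of the lattice
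points in question, $r=\dim U$, and let $V\gtrsim1$ be the covolume of
$\Lambda\cap U$. The section of the ellipsoid by $U$ has semi-axes
$h_1\ge\dots\ge h_r$ along unit vectors $e_i$. Here $h_1,h_2\lesssim H$,
and $h_i\lesssim t$ for $i\ge3$. As the lattice points of this section
span $U$, their number is $O(h_1\cdots h_r/V)$. This settles the cases
$r\le1$ and $r\ge5$.

Let $2\le r\le4$. The vectors $e_1,e_2$ are within $O(t/h_2)$ of $\C v$.
The ratio $\psi/V$ is the same for all real bases of $U$. Hence
Lemma~\ref{liouville} gives
\[
t/h_2\gtrsim|e_1\wedge_\C\dots\wedge_\C e_r|
\gtrsim V^{-n/(n-r+1)}\gtrsim V^{-4/(5-r)}.
\]
Together with $h_2\lesssim H$ this yields
$h_2\lesssim H^{(r-1)/4}t^{(5-r)/4}V$. Therefore
\[
h_1\cdots h_r/V\lesssim H(Ht^3)^{(r-1)/4}\le H+H^2t^3.\qedhere
\]
\end{proof}

\section{Obstacles in an abelian threefold}
The next lemma is a version of the compactness argument in \cite{W}.

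\begin{lemma}\label{open}
Given a real four-dimensional subspace $U$ and a complex plane $\Pi$ in
$\C^n$, some complex linear map $\C^n\to\C^2$ is injective on both. If
$\cL$ is very ample and $J$ is large, the transversal systems form a
non-empty open subset of $(H^0(A,\cL)^2)^J$.
\end{lemma}
\begin{proof}
In a suitable complex basis $U=\C^j\oplus\R^{4-2j}\oplus0$, so some
complex linear map to $\C^2$ is injective on $U$. Injectivity on $U$ and
on $\Pi$ are therefore both given by the non-vanishing of non-zero real
polynomials. This proves the first assertion.

For each triple $(x,U,\Pi)$ choose a pair of sections which vanishes at
$x$ with such a differential. By the implicit function theorem, the
condition in the definition of a transversal system is stable under small
changes of the triple and of the pair. The triples, with $x$ taken in $A$,
form a compact set. This gives both existence and openness.
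\end{proof}

Fix smooth probability measures $\chi$ on $\C$ and $\varphi$ on $\C^n$,
compactly supported in the open unit balls and with positive density at
the origin. Let $\varphi_\delta$ be the image of $\varphi$ in $A$ under
$x\mapsto\delta x$. We identify smooth measures on $A$ with their
densities with respect to the Haar probability measure. For
$\xi\in\Lambda^*$ put
$\hat\mu(\xi)=\int\exp(-2\pi i\operatorname{Re}\langle x,\xi\rangle)\,
d\mu(x)$.

\begin{proposition}\label{three}
Every transversal system on $B$ is a $\frac2{35}$-obstacle.
\end{proposition}
\begin{proof}
By compactness, the points $z$ in the definition of a transversal system
can be taken in compact sets $W_s\subset Z_s^\circ$, and with $Z_s$
$\alpha$-transverse to $\Pi$ at $z$ for a fixed $\alpha>0$.

Let $\gamma$ be an $(L,\alpha)$-disc. Put $v_0=\gamma'(0)$,
$\delta=L^{-2/35}$ and $\ell=\delta^{-8.2}$. Since $|\gamma''|\lesssim1/L$
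on $D_{L/2}$, we have
\begin{equation}\label{linear}
|\gamma(u)-\gamma(0)-uv_0|\lesssim\ell^2/L=\delta^{1.1}
\qquad(u\in D_\ell).
\end{equation}
Let $\mu$ be the image of $\chi$ in $B$ under $u\mapsto\ell uv_0$, and
let $\rho=\mu*\varphi_\delta$. For every $k$,
\[
|\hat\rho(\xi)|\lesssim_k
(1+\ell|\langle v_0,\xi\rangle|)^{-k}(1+\delta|\xi|)^{-k}.
\]
So the sum of $|\hat\rho(\xi)|$ over all $\xi$ outside
$R=R(v_0,\delta^{-1.01},\delta^{8.19})$ is $O(\delta^k)$ for every $k$.
As $8.19>8\cdot1.01$, Lemma~\ref{resonant} gives a real four-dimensional
$U$ with $R\subset U^\perp$. It follows that $\rho=\rho(0)+O(\delta^k)$ on
$U$. On the other hand $\rho(0)\gtrsim(\delta/\ell)^2$. Thus $\rho>0$ on
$U$ for large $L$.

By \eqref{linear}, every point of the image of $\gamma(0)+U$ in $B$ is now
within $2\delta$ of $\gamma(D_\ell)$. Apply this to the point $z$ which
belongs to the triple $(\gamma(0),U,\C v+\C w)$.
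\end{proof}

\section{Obstacles in dimension at least four}
In dimension four we need an exponent $c>1/3$. For this we work with the
curved disc itself and not with a piece of its tangent line. Throughout
this section $A$ is of cyclic type, $n\ge4$, $L$ is large and
\[
\delta=L^{-2/5}.
\]

\begin{proposition}\label{random}
Let $\cL$ be very ample. Let $\Omega\subset H^0(A,\cL^3)^2$ be an open set
containing a pair which vanishes to order at least three at some point.
Then there are $s^1,\dots,s^J\in\Omega$, integers $q,N$ and a non-empty
open set $O\subset A^q$ with the following property. For every $b\in O$
and almost every $a\in A^N$, the translates of the $s^j$ by the points
$a_i+b_l$ form a $\frac25$-obstacle.
\end{proposition}

The use of prescribed $2$-jets, an average over torsion points and a
second moment bound for random translates follows the treatment of
straight discs in \cite[Section~2]{WZ}. The exponent comes from the next
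lemma.

\begin{lemma}\label{energy}
Let $\gamma$ be an $(L,\frac12)$-disc. There are $u_0\in D_{L/4}$ and
$\ell$, with $\delta^{-1.2}\lesssim\ell\le\delta^{-2.1}$, such that:
\begin{enumerate}
\item $\gamma(u_0+u)=\gamma(u_0)+u\gamma'(u_0)+O(\delta^{0.1})$ for
$u\in D_\ell$;
\item the image $\mu$ of $\chi$ in $A$ under $u\mapsto\gamma(u_0+\ell u)$
satisfies
\[
E(t):=(\mu\times\mu)\{(x,y):\dist_A(x,y)\le t\}\lesssim t^{4.05}
\qquad(t\ge\delta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $|\gamma''|\le L^{-3}$ on $D_{L/8}$, call $\gamma$ flat and put $u_0=0$,
$\kappa=L^{-3}$. Otherwise let $u_0$ maximize
$(L/4-|u|)^{20}|\gamma''(u)|$ on $D_{L/4}$, and put
$\kappa=|\gamma''(u_0)|$ and $d=L/4-|u_0|$. Then $\kappa\lesssim1/L$ and
$d^{20}\kappa\gtrsim L^{17}$, so $d\gtrsim L^{0.9}=\delta^{-2.25}$.
Moreover $|\gamma''|\le2^{20}\kappa$ for $|u-u_0|\le d/2$. In the non-flat
case Cauchy's inequality therefore gives
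\begin{equation}\label{second}
|\gamma''(u)-\gamma''(u_0)|\le\kappa/2\qquad(|u-u_0|\le\delta^{-2.1}).
\end{equation}

In both cases put $\ell=\min(\delta^{-2.1},(\delta^{0.1}/\kappa)^{1/2})$
and $\beta=\kappa\ell^2\le\delta^{0.1}$. This gives (1), and
$\kappa\lesssim\delta^{2.5}$ gives $\ell\gtrsim\delta^{-1.2}$. Either
$\ell=\delta^{-2.1}$ or $\beta=\delta^{0.1}$, hence
\begin{equation}\label{gain}
\ell t(t+\beta)\gtrsim\delta^{-0.1}\qquad(t\ge\delta).
\end{equation}

To prove (2) we may assume $t$ small. We estimate the measure, divided by
$\ell^4$, of the set of pairs $u,u+h\in u_0+D_\ell$ with
\[
|\gamma(u+h)-\gamma(u)-\lambda|\le t
\]
for some $\lambda\in\Lambda$. If $v$ is the direction of $\gamma$, this
inequality forces $|h-\langle\lambda,v\rangle|\le t$. So $\lambda=0$
contributes $O((t/\ell)^2)=O(t^4\delta^{0.4})$.

Now let $H/2<|\lambda|\le H$ with $H$ dyadic, $1\lesssim H\lesssim\ell$.
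Then $|h|$ is comparable to $H$. Put $r=t+\kappa\ell H$. Since
$\gamma(u+h)-\gamma(u)=h\gamma'(u_0)+O(\kappa\ell H)$, the point $\lambda$
is within $O(r)$ of $\C\gamma'(u_0)$. By Lemma~\ref{count} there are
$O(H+H^2r^3)$ such $\lambda$.

For fixed $\lambda$ and $h$, the admissible $u$ form a set of diameter
$O(\ell t/r)$. This is trivial if $\kappa\ell H\le t$, which includes the
flat case. Otherwise it follows from \eqref{second}, by which the map
$u\mapsto\gamma(u+h)-\gamma(u)$ multiplies distances on its convex domain
by at least $\kappa|h|/2$. The contribution of $H$ is thus at most a
constant times
\[
\Big(\frac t\ell\Big)^2\Big(\frac tr\Big)^2(H+H^2r^3)
=t^4\Big(\frac H{\ell^2r^2}+\frac{H^2r}{\ell^2}\Big)
\lesssim t^4\Big(\frac1{\ell t(t+\beta)}+t+\beta\Big).
\]
Here we used $r\ge t$ and $(t+\beta)H/\ell\lesssim r\lesssim t+\beta$. By
\eqref{gain} the last expression is $O(t^4(\delta^{0.1}+t))$. The terms
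$H^2r/\ell^2$ sum geometrically, and there are $O(\log(1/\delta))$ values
of $H$. Hence
$E(t)\lesssim t^4(\delta^{0.1}\log(1/\delta)+t)\lesssim t^{4.05}$.
\end{proof}

\begin{lemma}\label{patch}
For $\Omega$ as in Proposition~\ref{random} there are
$s^1,\dots,s^J\in\Omega$, probability measures $\nu_j$ with compact
supports $W_j\subset Z_{s^j}^\circ$, and constants $0<\alpha<\frac12$ and
$C_0$ with the following property. For every orthonormal pair $(v,w)$ and
every real four-dimensional $U$ there is an index $j$ such that:
\begin{enumerate}
\item $Z_{s^j}$ is $2\alpha$-transverse to $\C v+\C w$ along $W_j$;
\item $|\hat\nu_j(\xi)|\le C_0|\xi|^{-2n-1}$ for $\xi\in U^\perp$;
\item $|\hat\nu_j(\xi)|\le C_0|\xi|^{2-n}$ if
$|\langle v,\xi\rangle|\le2\alpha|\xi|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(v,w,U)$. By Lemma~\ref{open} there are complex linear coordinates
$(y_1,y_2,z)\in\C^2\times\C^{n-2}$ in which $v=(1,0,0)$, $w=(0,1,0)$ and
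$U\cap\{y=0\}=0$. Centre them at the point where the given pair vanishes
to order three. The sections of $\cL^3$ generate $2$-jets. Adding a small
multiple of a pair with $2$-jet $(y_1,y_2-\sum z_i^2)$, we get
$s\in\Omega$ whose zero set is locally a graph
\[
y_1=O(|z|^3),\qquad y_2=\textstyle\sum z_i^2+O(|z|^3).
\]
Let $\nu$ be a smooth probability measure on a small piece of this graph.
Then (1) holds.

For $|\xi|=1$ the phase in $\hat\nu$ is, up to a constant,
$\operatorname{Re}(\xi_1y_1+\xi_2y_2+\xi'\cdot z)$, where
$\xi_1=\langle v,\xi\rangle$. If $\xi\in U^\perp$ then $|\xi'|\gtrsim1$.
The phase has no critical point on a small piece, and integration by parts
gives (2). If $|\xi_1|$ is small, then $|\xi'|\gtrsim1$ or
$|\xi_2|\gtrsim1$. In the second case the phase has non-degenerate Hessian
in the $2n-4$ real variables. The stationary phase estimate
(\cite[Section~7.7]{H}) gives (3).

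These bounds are uniform in a neighbourhood of $(v,w,U)$, and finitely
many such neighbourhoods cover the space of triples.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{random}]
Take the data of Lemma~\ref{patch}. For $b\in A^q$ let $\omega_b$ be the
average of the Dirac masses at $b_1,\dots,b_q$. Define the open set $O$ by
\begin{equation}\label{defO}
\sum_{\xi\ne0}C_0|\xi|^{-2n-1}|\hat\omega_b(\xi)|<1/4 .
\end{equation}
It is non-empty for suitable $q$: if $b$ lists the $m$-torsion points, then
$\hat\omega_b$ is supported on $m\Lambda^*$. Fix $b\in O$.

Let $(v,w)$ be orthonormal and $\gamma$ an $(L,\alpha)$-disc with direction
$v$. Take $u_0,\ell,\mu$ from Lemma~\ref{energy}, and put
$P=\delta^{-1/(10n^2)}$. By Lemma~\ref{resonant}, the set
$R=R(\gamma'(u_0),P,\delta)$ lies in some $U^\perp$. Choose $j$ for
$(v,w,U)$. Let $\nu$ be the image of $\nu_j*\omega_b$ under $x\mapsto-x$,
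and put $\rho=\mu*\nu*\varphi_\delta$. We claim that
\begin{equation}\label{zeroset}
\text{the set $\{\rho=0\}$ has Haar measure } O(P^{-0.05}).
\end{equation}

Consider first the frequencies $|\xi|\le P$. The constant term is $1$. The
other elements of $R$ contribute less than $1/4$, by \eqref{defO}. If
$\xi\notin R$, then
$\ell|\langle\gamma'(u_0),\xi\rangle|\gtrsim\delta^{-0.2}$, and
Lemma~\ref{energy}(1) gives $|\hat\mu(\xi)|\lesssim P\delta^{0.1}$. These
terms add up to $O(P^{2n+1}\delta^{0.1})=o(1)$. So the part of the Fourier
series of $\rho$ with $|\xi|\le P$ is at least $1/2$ everywhere. By
Parseval's identity and Chebyshev's inequality it remains to show
\[
\sum_{|\xi|>P}|\hat\rho(\xi)|^2\lesssim P^{-0.05}.
\]

If $|\langle v,\xi\rangle|>2\alpha|\xi|$, then
$|\langle\gamma',\xi\rangle|\ge\alpha|\xi|$ on the whole disc. Integration
by parts gives $|\hat\mu(\xi)|\lesssim(\ell|\xi|)^{-2n}$, so these $\xi$
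contribute $O(\ell^{-4n})$. For the others Lemma~\ref{patch}(3) applies.
Parseval's identity for $\mu*\varphi_{c_0/Q}$, with a small constant
$c_0$, gives
\[
\sum_{|\xi|\le Q}|\hat\mu(\xi)|^2\lesssim Q^{2n}E(1/Q).
\]
Hence the shell $Q/2<|\xi|\le Q$ contributes
$O(Q^4E(1/Q)(1+\delta Q)^{-6})$. For $Q\le1/\delta$ this is
$O(Q^{-0.05})$. For $Q>1/\delta$ we use $E(1/Q)\le E(\delta)$ and obtain
$O(\delta^{0.05}(\delta Q)^{-2})$. Summing over dyadic $Q>P$ proves
\eqref{zeroset}.

If $\rho(a_i)>0$, then $\gamma(u_0+D_\ell)$ comes within $\delta$ of some
$W_j+a_i+b_l$. For independent uniformly distributed $a_1,\dots,a_N$, the
probability that $\rho(a_i)=0$ for all $i$ is $O(P^{-0.05N})$.

Finally we treat all discs at once. For
$|u-u_0|\le\delta^{-2.1}=L^{0.84}$, the map $\gamma$ differs from its
Taylor polynomial of degree $9$ at $u_0$ by $O(L^{8.4-9})=o(\delta)$. The
data $v$, $w$, $\gamma(u_0)\in A$ and $\gamma^{(k)}(u_0)$, $1\le k\le9$,
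range over a bounded set. Divide it into $O(L^{C_1})$ cells of diameter
$L^{-10}$, where $C_1$ depends only on $n$. Choose one triple
$(\gamma,v,w)$ for each cell which occurs. If this representative has
$\rho(a_i)>0$ for some $i$, then every disc in its cell comes within
$2\delta$ of the same point of $W_j+a_i+b_l$, at a parameter in $D_{L/2}$.
The plane attached to that disc is still $\alpha$-transverse there.

The probability of a failure at scale $L$ is thus $O(L^{C_1}P^{-0.05N})$.
For large $N$ this is summable over dyadic $L$. By the Borel--Cantelli
lemma, for almost every $a$ there is no failure at large dyadic $L$. Other
values of $L$ are handled by restricting the disc.
\end{proof}

\section{Balls which lift to the blow-up}
Call a holomorphic map $G$ from $\B^n$ to a hermitian vector space
\emph{$\epsilon$-tame} if on the whole ball
\[
|dG-dG(0)|\le\epsilon|dG(0)|,\qquad
|{\wedge^2}dG-{\wedge^2}dG(0)|\le\epsilon|{\wedge^2}dG(0)|.
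\]
Here $|\cdot|$ is the euclidean norm of a matrix. We write $\|\cdot\|$ for
the operator norm.

\begin{proposition}\label{local}
Let $\pi:X\to A$ resolve the system $\cS$. There is $\epsilon>0$ with the
following property. Let $f:\B^n\to X$ be holomorphic, and suppose that a
lift $G$ of $\pi\circ f$ to the universal cover of $A$ is $\epsilon$-tame.
Let $\sigma_1\ge\sigma_2$ be the two largest singular values of $dG(0)$.
\begin{enumerate}
\item If $\cS$ is transversal, then $\sigma_2\lesssim1$.
\item If $\cS$ is a $c$-obstacle, then $\sigma_1^c\sigma_2\lesssim1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\sigma_2>0$. Restrict $G$ to a plane with unitary
coordinates $x_1,x_2$ such that $\partial_1G(0)=\sigma_1v$ and
$\partial_2G(0)=\sigma_2w$, with $(v,w)$ orthonormal. Put
$u=\langle G-G(0),v\rangle$ and $t=\sigma_2x_2$. The differential of
$x\mapsto(u/\sigma_1,x_2)$ is within $O(\epsilon)$ of the identity. So we
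can use $(u,t)$ as coordinates, and we get a map $G(u,t)$ on
$D_{\sigma_1/2}\times D_{\sigma_2/2}$ with
\[
\partial_uG=\frac{\partial_1G}{\partial_1u}=v+O(\epsilon),\qquad
\partial_uG\wedge\partial_tG=
\frac{\partial_1G\wedge\partial_2G}{\sigma_2\,\partial_1u}
=v\wedge w+O(\epsilon).
\]
Since $\langle\partial_uG,v\rangle=1$ and $\langle\partial_tG,v\rangle=0$,
contraction with $v$ gives $\partial_tG=w+O(\epsilon)$.

The map $G(u,t)$ cannot meet any $Z_s^\circ$ transversally. Indeed, it
lifts to $X$, so the preimage of $Z_s$ is locally the zero set of one
function of two variables and has no isolated point.

$(1)$. Apply the definition with $U=\Pi=\C v+\C w$. The affine map
$G(0)+uv+tw$ meets some $Z_s^\circ$ transversally. By compactness this
happens inside a bidisc of fixed radius $R$, and it persists under
perturbations of a fixed small size on that bidisc. For small $\epsilon$
it follows that $\sigma_2\le2R$.

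$(2)$. We may assume that $L=\sigma_1/2$ is large. Suppose that
$\sigma_2/2\ge\delta:=CL^{-c}$, where $C$ is a large constant. For small
$\epsilon$ the map $G(\cdot,0)$ is an $(L,\alpha)$-disc. Take $s$, $z$ and
$u$ as in the definition of an obstacle. Near $z$ the set $Z_s$ is defined
by a map $h$ to $\C^2$ whose differential at $z$ is the orthogonal
projection to the normal plane. As $W_s$ is compact, we may assume uniform
bounds for the domain and the derivatives of $h$.

On the ball of radius $\delta$ about $(u,0)$, the differential of
$h\circ G$ is within $O(\epsilon+\delta)\le\alpha/2$ of a fixed linear map
whose singular values are at least $\alpha$. The image of this ball
therefore contains the ball of radius $\alpha\delta/2$ about
$h(G(u,0))=O(L^{-c})$. For large $C$ it contains $0$. This is a
transversal intersection, which is impossible.
\end{proof}

\section{Bounding the Jacobian}
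\begin{proposition}\label{jac}
A modification $\pi:X\to A$ is measure hyperbolic in each of the following
cases.
\begin{enumerate}
\item $\dim A\ge4$ and $\pi$ resolves a $\frac25$-obstacle.
\item $A=B^9$, the map $\pi$ resolves a transversal system on $A$, and each
$p\circ\pi$, $p\in\mathcal P$, resolves a transversal system on $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $n=\dim A$, let $f:\B^n\to X$ be holomorphic, let $F:\B^n\to\C^n$ be a
lift of $\pi\circ f$, and put $J=\det dF$. We show that $|J(0)|\lesssim1$.
Then $\Psi_X\gtrsim|\pi^*(dz_1\wedge\dots\wedge dz_n)|$, which proves the
proposition.

Let $\mathcal G$ consist of $F$ and, in case (2), of the maps $p\circ F$
for $p\in\mathcal P$. Fix $\epsilon$ so small that
Proposition~\ref{local} applies to each of them.

\emph{Step 1. If all maps in $\mathcal G$ are $\epsilon$-tame, then}
\begin{equation}\label{tame}
|J(0)|\,\|dF(0)\|^{1/35}\lesssim1 .
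\end{equation}
Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $dF(0)$. We may
assume $\sigma_1\ge1$. In case (1),
\[
|J(0)|\le\sigma_1\sigma_2^{n-1}\lesssim\sigma_1^{1-2(n-1)/5}
\le\sigma_1^{-1/5}.
\]

In case (2) choose $i$ with $\|\mathrm{pr}_i\,dF(0)\|\ge\sigma_1/3$. For
each $j\ne i$ choose a sign with
$\|(\mathrm{pr}_i\pm\mathrm{pr}_j)\,dF(0)\|\ge\sigma_1/3$. The nine chosen
homomorphisms are the components of an automorphism of $\C^{27}$ from a
fixed finite list. By Propositions~\ref{three} and~\ref{local}(2), each of
their compositions with $dF(0)$ is within $O(\sigma_1^{-2/35})$ of a map of
rank one. Hence $\sigma_{10}\lesssim\sigma_1^{-2/35}$.
Proposition~\ref{local}(1) gives $\sigma_2\lesssim1$. So
\[
|J(0)|\le\sigma_1\sigma_2^8\sigma_{10}^{18}\lesssim\sigma_1^{-1/35}.
\]

\emph{Step 2. Any $F$ is tame on small balls about most points.}
This is a form of Nevanlinna's lemma on the logarithmic derivative. We may
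assume that $f$ is holomorphic near the closed ball and that $|J(0)|\ge1$.
Write $\B_r$ for the ball of radius $r$ and put
\[
T(r)=2+\log\sup_{|x|\le r}\|dF(x)\|\ge2 .
\]
Fix $0\le r<1$ and put $d=(1-r)/10$ and $T=T(r+5d)$.

All singular values of $dF(0)$ are at least $e^{-nT}$. So each of the
vector-valued functions $dG$ and $\wedge^2dG$, $G\in\mathcal G$, has norm
at least $e^{-O(T)}$ at $0$ and at most $e^{O(T)}$ on $\B_{r+5d}$. For each
of them choose unitary coordinates in which all components are equal at
$0$, and let $g$ be any component. For a suitable constant $C$ the function
$h=CT-\log|g|$ is positive and superharmonic on $\B_{r+5d}$, and
$h(0)\lesssim T$. Hence $\int_{\B_{r+5d}}h\lesssim T$.

It follows that $\{h>T^2\}$ has measure $O(1/T)$. By the Poincar\'e--Lelong
formula, tested against a cut-off function, the divisor of $g$ has volume
$O(T/d^2)$ in $\B_{r+4d}$. Put $\rho_1=d/T$. If $x\in\B_{r+d}$ is within
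$\rho_1$ of this divisor, then by Lelong's inequality the divisor has
volume $\gtrsim\rho_1^{2n-2}$ in the ball of radius $2\rho_1$ about $x$. By
Fubini's theorem such $x$ form a set of measure
$O(\rho_1^2T/d^2)=O(1/T)$.

Call $x\in\B_{r+d}$ good if it lies outside these two sets for every $g$.
Then $h$ is positive and harmonic on the ball of radius $\rho_1$ about
$x$, and $h(x)\le T^2$. Harnack's inequality gives
$|dg/g|\lesssim T^2/\rho_1$ on the ball of half the radius. Let
$\rho=c_0d/T^3$ with a small constant $c_0$. Then
$|g(x+\rho y)-g(x)|\le\epsilon|g(x)|$ for $y\in\B^n$. So Step 1 applies to
$y\mapsto f(x+\rho y)$.

\emph{Step 3. Averaging.}
Put $\phi=\log|J|+\frac1{35}\log\|dF\|$. At good points \eqref{tame} gives
$\phi^+\lesssim\log(T/d)$. On the rest of $\B_{r+d}$, which has measure
$O(1/T)$, we have $\phi^+\lesssim T$. With all integrals taken over
$\B_{r+d}$, this gives $\int\phi^+\lesssim\log(T/d)$.

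Since $|J|\le\|dF\|^n$, we have $\log^+|J|\le\phi^+$. Since $\log|J|$ is
subharmonic and non-negative at $0$, we have
$\int\log^-|J|\le\int\log^+|J|$. Consequently
\[
\tfrac1{35}\int\log^+\|dF\|\le\int\phi^++\int\log^-|J|\lesssim\log(T/d).
\]
The sub-mean value inequality on balls of radius $d$ now yields
\[
T(r)\lesssim d^{-2n}\log(T/d)
\lesssim(1-r)^{-2n-1}\,T\big(\tfrac{1+r}2\big)^{1/2}.
\]
The finite number $T^*=\sup_r(1-r)^{4n+2}T(r)$ thus satisfies
$T^*\lesssim\sqrt{T^*}$. Hence $T(0)\le T^*\lesssim1$, and $|J(0)|$ is
bounded.
\end{proof}

\section{Galois conjugation and rational points}
Let $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ be neither the identity
nor complex conjugation. On a suitable number field, $\sigma$ and the
inclusion into $\C$ define different places. By the Main theorem, $\sigma$
carries some projective Oka manifold defined over $\overline\Q$ to a
measure hyperbolic one. So the identity and complex conjugation are the
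only elements of the absolute Galois group which preserve any one of our
three properties. For dominability and $\Aut(\C)$ the corresponding
statement is \cite[Theorem~1.5]{WZ}.

The varieties in part (1) are birational to abelian varieties, so their
rational points are potentially dense. Taking $k=\Q$ and $S=\emptyset$
gives a measure hyperbolic variety over $\Q$ with this property. More
generally, none of the three analytic properties is equivalent to a
condition on rational points which does not single out an archimedean
place.

For threefolds, Step 1 above would require a $c$-obstacle with $c>1/2$,
and there is none. A disc of radius $L$ in the complex line through a
lattice vector has an image of area $O(L)$ in $A$. The translations which
bring it within $\delta$ of a given curve therefore form a set of measure
$O(L\delta^2)$. A different argument is needed in dimension three.

\end{document}
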